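\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{mthm}[thm]{Main Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\newcommand{\dd}{\mathrm d}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\gr}{\mathfrak g}
\newcommand{\sH}{\mathscr H}
\newcommand{\ad}{\mathrm{ad}}

\title{The arithmetic self-intersection number of the Fermat curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

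\begin{document}

\begin{abstract}
Let $F_N$ be the Fermat curve of exponent $N$. The arithmetic self-intersection number of its dualizing sheaf has been bounded from above and below by Curilla, K\"uhn, and M\"uller. We compute it exactly, as a finite expression in hypergeometric values at $1$ and logarithms of primes. We do this for the admissible dualizing sheaf of every abelian cover of the line branched at three points, and for the minimal regular model of $F_p$ over $\ZZ[\zeta_p]$. We also obtain exact formulas for the Kawazumi--Zhang invariant and for the Beilinson--Bloch height of the Gross--Schoen cycle of these curves.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Arithmetic self-intersection numbers}
Let $X$ be a curve of genus $g\geq2$ over a number field. The dualizing sheaf of its minimal regular model, equipped with the Arakelov metric, has a self-intersection number $\overline\omega^2$. In 1993, Zhang \cite{zhang1} introduced the admissible variant $\omega_\ad^2$, which does not depend on a model and measures the N\'eron--Tate height of $X$ in its Jacobian. He later showed in \cite{zhang2} that $\omega_\ad^2$ and certain local invariants $\varphi_v$ determine the Beilinson--Bloch height of the Gross--Schoen cycle \cite{grossschoen} on $X^3$.

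These numbers are hard to evaluate. In 1990, Bost, Mestre, and Moret-Bailly \cite{bmm} computed $\overline\omega^2$ numerically for the curve $y^2+y=x^5$. For modular curves there are asymptotic formulas, beginning with the work of Abbes and Ullmo \cite{abbesullmo}; see also \cite{mayer, gradospippich, dolcemercuri}.

The case of the Fermat curves has been asked about since the early days of Arakelov theory, see the introduction of \cite{curillakuehn}. K\"uhn \cite{kuehn} gave a first upper bound. For the minimal regular model of $F_p$ over $\ZZ[\zeta_p]$, Curilla and K\"uhn \cite{curillakuehn} improved it to a bound of order $p^3\log p$ with unspecified constants, and Curilla and M\"uller \cite{curillamueller} treated odd squarefree exponents. Lower bounds are due to K\"uhn and M\"uller \cite{kuehnmueller}. What is missing for an exact result is the value of the Arakelov Green function at a pair of cusps. The situation for the Gross--Schoen cycle is similar. The Abel--Jacobi image of the closely related Ceresa cycle of $F_N$ was computed by Harris \cite{harris} for $N=4$ and by Otsubo \cite{otsubo} in general, but we know of no earlier formula for the height.

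\subsection{Main result}
Let $p\geq5$ be a prime and $g=(p-1)(p-2)/2$. For the minimal regular model of $F_p$ over $\ZZ[\zeta_p]$, we prove (see Theorem \ref{thm_minimal})
\[
\overline\omega^2=(p-1)(p-3)\Biggl(\frac{2\pi}{p}\sum_{j=1}^{p-1}(p-j)\cot\frac{\pi j}{p}-\frac{2}{pg}\sum_{\alpha_1,\alpha_2}R(\alpha_1,\alpha_2)+\log p\Biggr).
\]
Here, each $\alpha_j=(a_j,b_j,c_j)$ runs through the $g$ triples of positive elements of $\frac1p\ZZ$ with sum $1$, and
\begin{equation}\label{eq_R}
\begin{split}
R(\alpha_1,\alpha_2):={}&\sum_{n\geq1}\frac{(a_1)_n(c_2)_n}{n\,(1-c_1)_n(1-a_2)_n}\\
&+\frac\pi2(\cot\pi c_1+\cot\pi c_2)\,E(c_1,a_1;c_2,a_2)\,E(c_2,b_2;c_1,b_1),
\end{split}
\end{equation}
where $E$ is the normalized ${}_3F_2$-value \eqref{eq_E}.

This formula comes from a computation that applies to every abelian cover of $\PP^1$ branched at three points, with no restriction on its degree. Such covers include all Fermat curves and the Klein quartic. For each of them, Theorem \ref{thm_main} gives $\omega_\ad^2$, the Kawazumi--Zhang invariant $\varphi_\infty$, and the height of the Gross--Schoen cycle in terms of one hypergeometric function $\Theta$. As a consequence, we determine the constant term in the asymptotics of $\omega_\ad^2(F_N)/(2g-2)$, with an error $O(N^{-1}\log^2N)$ (see Theorem \ref{thm_asymptotic}).

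Two quantities are left as integrals. One is the constant just mentioned. The other is a local term in the height of the Gross--Schoen cycle, which is the integral of a counting function along a segment and vanishes for prime exponent.

Following de Jong \cite{dejong}, we write $\omega_\ad^2$ as a sum of logarithmic energies of measures on the projective line. At every place, the measure splits according to the characters of the covering group. At the infinite place, each piece is the area measure of a doubled Euclidean triangle. We move it onto one side of the triangle by means of an explicit potential and evaluate the correction by Stokes' theorem. The principle that complex integrals of this kind are quadratic expressions in real ones goes back to Dotsenko and Fateev \cite{dotsenkofateev}. At a finite place, each piece is a point mass at one of the discs that occur in the work of Coleman--McCallum \cite{colemanmccallum} and Obus \cite{obus} on stable reduction.

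\subsection{Outline of the article}
Section \ref{sect:2} fixes the notation and recalls the results that we use. In Section \ref{sect:3}, we express $\omega_\ad^2$ through local energies (see Proposition \ref{prop_energy}). Section \ref{sect:4} treats the infinite place and Section \ref{sect:5} the finite places. In Section \ref{sect:6}, we add up the contributions (see Theorem \ref{thm_main}). In Section \ref{sect:7}, we specialize to the Fermat curves.

\section{Background material}\label{sect:2}
We first introduce the curves, then recall the admissible pairing, and finally define the special functions that appear in our formulas.

\subsection{Quotients of the Fermat curves}
Let $F_N$ be the projective curve over $\QQ$ with affine equation $x^N+y^N=1$, let $t:=x^N$, and put
\[
A_N:=\bigl\{(a,b,c)\in(\tfrac1N\ZZ/\ZZ)^3\bigm| a+b+c=0\bigr\}.
\]
For $\alpha=(a,b,c)\in A_N$, the function $f_\alpha:=t^a(1-t)^b=x^{Na}y^{Nb}$ is well defined up to a factor in $\QQ(t)$. We fix a subgroup $A\subseteq A_N$ of order $d$ and let $X=X_A$ be the smooth projective curve with function field $\QQ(t,f_\alpha\mid\alpha\in A)$. Over $\overline\QQ$, the map $t\colon X\to\PP^1$ is Galois of degree $d$, and $A$ is the character group of its Galois group $G$. Every abelian cover of $\PP^1$ unramified outside $0,1,\infty$ arises in this way, and $A=A_N$ gives $F_N$. We assume that the genus $g$ of $X$ is at least $2$.

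Let $A^\circ\subseteq A$ be the set of elements with three non-zero entries. We represent them by triples in $(0,1)^3$ and let $A^+$ be the subset on which $a+b+c=1$. Then $A^\circ$ is the disjoint union of $A^+$ and $-A^+$. The forms
\[
t^{a-1}(1-t)^{b-1}\,\dd t\qquad(\alpha\in A^+)
\]
are a basis of $H^0(X,\Omega^1)$, and $G$ acts on them by the characters $\alpha$. In particular, $|A^+|=g$.

The points above $0,1,\infty$ are called \emph{cusps}. By a theorem of Rohrlich \cite{rohrlich}, every divisor of degree zero supported on the cusps of $F_N$ is torsion, and the same then holds on $X$. The divisor of $\dd t$ is supported on the cusps, so $\omega-(2g-2)P$ is torsion for every cusp $P$.

\subsection{The admissible pairing}\label{sect:2.2}
Let $X_\infty:=X(\CC)$. For a prime $p$, let $X_p$ be the Berkovich space of $X$ over $\CC_p$, where $|p|_p=1/p$; lengths in $X_p$ are measured with the natural logarithm. We normalize $\ddc$ by $\ddc\log|f|_v=\delta_{\divi f}$, so that $\ddc=\frac i\pi\partial\overline\partial$ for $v=\infty$.

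Each $X_v$ carries a canonical probability measure $\mu_v$, invariant under automorphisms. If $\omega_1,\dots,\omega_g$ are holomorphic differentials such that the forms $\eta_{jk}:=\frac i2\omega_j\wedge\overline\omega_k$ satisfy $\int\eta_{jk}=\delta_{jk}$, then $\mu_\infty=\frac1g\sum_j\eta_{jj}$. A point $y\in X_p$ of type $2$ has a residue curve $C_y$, of genus $g(y)$, and we have
\begin{equation}\label{eq_genus}
g=b_1(X_p)+\sum_yg(y).
\end{equation}
If $b_1(X_p)=0$, then $\mu_p=\frac1g\sum_yg(y)\delta_y$, see \cite[\S3]{zhang1}.

The Green function $\gr_v$ is defined by $\ddc\gr_v(P,\cdot)=\mu_v-\delta_P$ and $\int\gr_v(P,\cdot)\,\mu_v=0$. We divide Zhang's pairing $(\cdot,\cdot)_\ad$ by the degree of the number field over which it is computed, and put $\omega_\ad^2:=(\omega,\omega)_\ad$. We need the following properties, see \cite[\S\S4--5]{zhang1} and \cite[\S\S2--3]{dejong}.
\begin{itemize}
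\item[(i)] For disjoint divisors $D,D'$ defined over $\QQ$, we have $(D,D')_\ad=\sum_v\gr_v(D,D')$.
\item[(ii)] For every point $P$, we have $(\omega,P)_\ad=-(P,P)_\ad$.
\item[(iii)] An admissible line bundle which is torsion on $X$ has self-intersection zero.
\end{itemize}

Let $\Delta$ be the Gross--Schoen cycle on $X^3$ based at a cusp, and let $\langle\Delta,\Delta\rangle$ be its Beilinson--Bloch height, normalized in the same way. By \cite[Theorem 1.3.1]{zhang2},
\begin{equation}\label{eq_zhang}
\langle\Delta,\Delta\rangle=\frac{2g+1}{2g-2}\,\omega_\ad^2-\sum_v\varphi_v,\qquad
\varphi_\infty=2\sum_{j,k}\iint\gr_\infty(x,y)\,\eta_{jk}(x)\,\overline{\eta_{jk}(y)}.
\end{equation}
The number $\varphi_\infty$ is the Kawazumi--Zhang invariant. If $b_1(X_p)=0$, then by \cite[\S4.4]{zhang2},
\begin{equation}\label{eq_phitree}
\varphi_p=\sum_e\frac{2\,i_e(g-i_e)}{g}\,\ell(e).
\end{equation}
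Here $e$ runs through the edges of a finite subtree containing all points of positive genus, $\ell(e)$ is the length of $e$, and $i_e$ is the total genus on one side of $e$.

\subsection{Hypergeometric functions}
By a \emph{triple} we mean $\alpha=(a,b,c)\in\RR^3$ with $a+b+c=1$, $0<a,b<1$, and $c\neq0$. It is \emph{positive} if $c>0$. The elements of $A^+$ are positive triples. We put
\[
\alpha^*:=(1-a,1-b,-c),\qquad k_\alpha:=\cot\pi a+\cot\pi b=\frac{\sin\pi c}{\sin\pi a\,\sin\pi b},
\]
so that $k_{\alpha^*}=-k_\alpha$. Objects attached to a triple $\alpha_j$ will simply carry the index $j$. We write $B$ for the beta function, $\psi=\Gamma'/\Gamma$, and
\[
\Psi(x):=\psi(x)+\psi(1-x)-2\psi(1).
\]

Let $x_1,y_1,y_2$, and $x_1+x_2$ be positive, and let $B(x_2,y_2)$ be finite and non-zero. We define
\begin{equation}\label{eq_E}
\begin{split}
E(x_1,y_1;x_2,y_2)&:=\iint\limits_{0<s_1<s_2<1}\ \prod_{j=1}^2\frac{s_j^{x_j-1}(1-s_j)^{y_j-1}\,\dd s_j}{B(x_j,y_j)}\\
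&\phantom:=\frac{B(x_1+x_2,y_2)}{x_1B(x_1,y_1)B(x_2,y_2)}\;
{}_3F_2\left(\begin{matrix}x_1,\ 1-y_1,\ x_1+x_2\\ 1+x_1,\ x_1+x_2+y_2\end{matrix};1\right).
\end{split}
\end{equation}
The second expression follows by expanding $(1-s_1)^{y_1-1}$. These are the iterated integrals of \cite{harris, otsubo}. If all four arguments are positive, we have $0\leq E\leq1$ and
\begin{equation}\label{eq_Esym}
1-E(x_1,y_1;x_2,y_2)=E(x_2,y_2;x_1,y_1)=E(y_1,x_1;y_2,x_2).
\end{equation}

For a positive triple $\alpha_1$ and a triple $\alpha_2$ with $c_1+c_2>0$, we set
\begin{align*}
S(\alpha_1,\alpha_2)&:=\sum_{n\geq1}\frac{(a_1)_n(c_2)_n}{n\,(1-c_1)_n(1-a_2)_n},\\
T(\alpha_1,\alpha_2)&:=\frac\pi2k_2\,E(a_2,b_2;a_1,b_1)\\
&\qquad+\frac\pi2(\cot\pi c_1+\cot\pi c_2)\,E(c_1,a_1;c_2,a_2)\,E(c_1,b_1;c_2,b_2),\\
\Theta(\alpha_1,\alpha_2)&:=T(\alpha_1,\alpha_2)-S(\alpha_1,\alpha_2).
\end{align*}
The series $S$ is a multiple of a ${}_4F_3$-value at $1$; its terms are $O(n^{-1-b_1-b_2})$.

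\section{A reduction to the projective line}\label{sect:3}
In this section, we express $\omega_\ad^2$ through the measures $\nu_v:=t_*\mu_v$. We put
\[
u_v(z):=\int\log|z-s|_v\,\nu_v(s),\qquad I_v:=\int u_v\,\nu_v.
\]
At a finite place, the kernel is extended to the Berkovich line as usual. Its value at the points given by two closed discs with centres $z_1,z_2$ and radii $r_1,r_2$ is $\log\max(|z_1-z_2|_p,r_1,r_2)$.

The next proposition is due to de Jong \cite[\S4]{dejong} for Galois covers with a totally ramified point. The cover $t$ need not have such a point, and we use Rohrlich's theorem in its place. For $z\in\{0,1,\infty\}$, let $D_z:=t^*(z)$.

\begin{prop}\label{prop_energy}
We have $\gr_v(D_0,D_\infty)=d\,(u_v(0)-I_v)$ for every place $v$, and
\[
\omega_\ad^2=\frac{4g(g-1)}{d}\sum_vI_v.
\]
\end{prop}

\begin{proof}
Since $\mu_v$ is $G$-invariant, we have $t^*\nu_v=d\,\mu_v$. Hence $u_v\circ t$ and $\gr_v(D_\infty,\cdot)$ have the same image under $\ddc$. Integration against $\mu_v$ determines their constant difference:
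\[
u_v\circ t=\gr_v(D_\infty,\cdot)+I_v.
\]
Evaluation at $D_0$ gives the first claim. In the same way, $\log|t|_v=\gr_v(D_\infty-D_0,\cdot)+u_v(0)$, and evaluation at $D_1$ gives
\begin{equation}\label{eq_u0}
d\,u_v(0)=\gr_v(D_0-D_\infty,D_1).
\end{equation}

Let $P$ and $Q$ be cusps. Applying (ii) and (iii) to $\omega-(2g-2)P$, we find
\[
\omega_\ad^2=-4g(g-1)(P,P)_\ad.
\]
Thus $(P,P)_\ad=(Q,Q)_\ad$, and (iii) applied to $P-Q$ yields $(P,Q)_\ad=(P,P)_\ad$. By (i) and \eqref{eq_u0}, it follows that $\sum_vu_v(0)=0$. Therefore
\[
d^2(P,P)_\ad=(D_0,D_\infty)_\ad=-d\sum_vI_v,
\]
which proves the second claim.
\end{proof}

\section{The complex contribution}\label{sect:4}
In this section, we compute $I_\infty$ and $\varphi_\infty$. Two lemmas on the Schwarz--Christoffel map come first. They are then used in Propositions \ref{prop_J} and \ref{prop_K}.

For a triple $\alpha$ and $z$ in the closure of the upper half-plane $\HH$, let
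\[
W_\alpha(z):=\frac1{B(a,b)}\int_0^zs^{a-1}(1-s)^{b-1}\,\dd s,
\]
with the branch that is positive on $(0,1)$. The function $|W_\alpha'|$ is single-valued on $\CC\setminus\{0,1\}$. We define a signed measure on $\CC$ and a probability measure on $[0,1]$ by
\[
\nu_\alpha:=k_\alpha|W_\alpha'(z)|^2\,\dd x\,\dd y\quad(z=x+iy),\qquad\beta_\alpha:=\dd W_\alpha|_{[0,1]}.
\]

Let $\alpha$ be positive. Then $W_\alpha$ maps $\HH$ onto the triangle with angles $\pi a,\pi b,\pi c$ at the vertices
\[
0,\qquad1,\qquad\tau_\alpha:=W_\alpha(\infty)=(\cot\pi a+i)/k_\alpha.
\]
Its area is $1/(2k_\alpha)$, so $\nu_\alpha$ is a probability measure. We put
\[
U_\alpha(z):=\int\log|z-s|\,\nu_\alpha(s),\qquad V_\alpha(z):=\int\log|z-s|\,\beta_\alpha(s),
\]
and define $q_\alpha$ on $\CC$ by $q_\alpha(z)=q_\alpha(\overline z):=\frac\pi2k_\alpha|W_\alpha(z)-\tau_\alpha|^2$ for $\Ima z\geq0$.

\begin{lem}\label{lem_potential}
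Let $\alpha$ be a positive triple. Then $\ddc q_\alpha=\nu_\alpha-\beta_\alpha$ and $U_\alpha=V_\alpha+q_\alpha$. For $0\leq x\leq1$, we have
\[
U_\alpha(x)=\frac{\Psi(a)-\Psi(c)}2+\frac\pi2k_\alpha W_\alpha(x)^2-\sum_{n\geq1}\frac{(c)_n}{(1-a)_n}\frac{x^n}n.
\]
\end{lem}

\begin{proof}
We drop the index $\alpha$. On each of the half-lines $(-\infty,0)$ and $(1,\infty)$, the function $W-\tau$ has constant argument. By Schwarz reflection, $q$ is therefore smooth off $[0,1]$, and there $\ddc q=\nu$. For $0<x<1$, we have
\[
\partial_yq(x+i0)=-\pi k\,\Ima(\tau)\,W'(x)=-\pi W'(x),
\]
so the jump of the normal derivative contributes $-\beta$. There are no point masses at $0$ and $1$, because $q$ is continuous with gradient $O(|z|^{a-1})$ and $O(|1-z|^{b-1})$, respectively. Thus $U-V-q$ is harmonic on $\CC$. It tends to $0$ at infinity, hence it vanishes.

For $z\notin[0,1]$, let $C(z):=\int(s-z)^{-1}\beta(s)$. The derivative of $s^a(1-s)^b/(s-z)$ with respect to $s$ has integral zero over $[0,1]$. This gives
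\[
z(1-z)\,C'+\bigl(1-a-(1+c)z\bigr)\,C=c.
\]
The homogeneous equation is solved by $W'$. Determining the power series solution, we find for $z\in\HH$ with $|z|<1$ that
\[
C(z)=\sum_{n\geq1}\frac{(c)_n}{(1-a)_n}z^{n-1}+m\,W'(z)
\]
with a constant $m$. As $\Ima C(x+i0)=\pi W'(x)$ on $(0,1)$ and $C$ is real on $(-1,0)$, we get $m=\pi(i-\cot\pi a)$. Now $V'(x)=-\Rea C(x+i0)$, so on $[0,1]$ we have
\begin{align*}
V(x)&=V(0)+\pi\cot(\pi a)\,W(x)-\sum_{n\geq1}\frac{(c)_n}{(1-a)_n}\frac{x^n}n,\\
q(x)&=q(0)-\pi\cot(\pi a)\,W(x)+\frac\pi2k\,W(x)^2.
\end{align*}
Finally, $V(0)=\psi(a)-\psi(1-c)$ and $q(0)=\frac\pi2(\cot\pi a+\cot\pi c)$. By the reflection formula $\psi(1-x)-\psi(x)=\pi\cot\pi x$, their sum is $\frac12(\Psi(a)-\Psi(c))$.
\end{proof}

\begin{lem}\label{lem_area}
Let $\alpha_1$ be a positive triple and $\alpha_2$ a triple with $c_1+c_2>0$. Then
\[
\int_\CC q_1\,\nu_2=T(\alpha_1,\alpha_2)-\frac\pi2k_2\int_0^1W_2^2\,\dd W_1.
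\]
\end{lem}

\begin{proof}
The function $Y(z):=\int_\infty^z(W_1-\tau_1)\,\dd W_2$ is holomorphic on $\HH$, continuous on its closure, and $O(|z|^{-c_1-c_2})$ at infinity. Its derivative is $O(|z|^{a_2-1})$ near $0$ and $O(|1-z|^{b_2-1})$ near $1$. Stokes' theorem therefore gives
\begin{equation}\label{eq_stokes}
\int_\CC q_1\,\nu_2=\pi k_1k_2\int_\HH|Y'|^2\,\dd x\,\dd y=\frac\pi2k_1k_2\Ima\int_\RR\overline Y\,\dd Y.
\end{equation}
We parametrize $(-\infty,0)$ by $z=1-1/s$ and $(1,\infty)$ by $z=1/s$, where $0<s<1$. The form $z^{a-1}(1-z)^{b-1}\dd z$ becomes
\[
-e^{i\pi a}s^{c-1}(1-s)^{a-1}\dd s\qquad\text{and}\qquad e^{-i\pi b}s^{c-1}(1-s)^{b-1}\dd s,
\]
respectively. Hence $Y$ has constant argument on each half-line, and these do not contribute to \eqref{eq_stokes}. Since $B(c,a)/B(a,b)=\sin\pi b/\sin\pi c$, we also obtain
\[
Y(0)=E(c_1,a_1;c_2,a_2)\prod_{j=1}^2\frac{e^{i\pi a_j}\sin\pi b_j}{\sin\pi c_j},\quad
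Y(1)=E(c_1,b_1;c_2,b_2)\prod_{j=1}^2\frac{e^{-i\pi b_j}\sin\pi a_j}{\sin\pi c_j}.
\]
It follows that
\[
k_1k_2\Ima\bigl(\overline{Y(0)}\,Y(1)\bigr)=(\cot\pi c_1+\cot\pi c_2)\,E(c_1,a_1;c_2,a_2)\,E(c_1,b_1;c_2,b_2).
\]
On $[0,1]$ we have $Y=Y(0)+M-\tau_1W_2$ with the real function $M(x):=\int_0^xW_1\,\dd W_2$. As $\Ima\tau_1=1/k_1$, this yields
\[
\Ima\int_0^1\overline Y\,\dd Y=\Ima\bigl(\overline{Y(0)}\,Y(1)\bigr)+\frac1{k_1}\int_0^1(W_2\,\dd M-M\,\dd W_2).
\]
By partial integration, the last integral equals
\[
2\int_0^1W_1W_2\,\dd W_2-M(1)=1-M(1)-\int_0^1W_2^2\,\dd W_1.
\]
By \eqref{eq_Esym}, we have $1-M(1)=E(a_2,b_2;a_1,b_1)$. Inserting this into \eqref{eq_stokes} proves the lemma.
\end{proof}

\begin{prop}\label{prop_J}
For positive triples $\alpha_1,\alpha_2$, the energy $J_\infty(\alpha_1,\alpha_2):=\int U_1\,\nu_2$ equals
\begin{equation}\label{eq_Jinf}
J_\infty(\alpha_1,\alpha_2)=\frac{\Psi(a_2)-\Psi(c_2)}2+\Theta(\alpha_1,\alpha_2).
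\end{equation}
Moreover, we have $I_\infty=g^{-2}\sum_{\alpha_1,\alpha_2\in A^+}J_\infty(\alpha_1,\alpha_2)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem_potential} and Fubini's theorem,
\[
\int U_1\,\nu_2=\int V_1\,\nu_2+\int q_1\,\nu_2=\int U_2\,\beta_1+\int q_1\,\nu_2.
\]
We insert the expansion of $U_2$ and use $\int x^n\beta_1=(a_1)_n/(1-c_1)_n$. The term $\frac\pi2k_2\int W_2^2\,\dd W_1$ cancels against the one in Lemma \ref{lem_area}, and \eqref{eq_Jinf} remains.

For $\alpha\in A^+$, the forms $\sqrt{k_\alpha/d}\;\dd W_\alpha$ extend to holomorphic differentials on $X$ of norm one. They are orthogonal, as their characters are distinct. Hence $\nu_\infty=\frac1g\sum_{\alpha\in A^+}\nu_\alpha$, which gives the second claim.
\end{proof}

We form the $\eta_{\alpha_1\alpha_2}$ of Section \ref{sect:2.2} with this orthonormal basis. For distinct $\alpha_1,\alpha_2\in A^+$, we put
\[
K(\alpha_1,\alpha_2):=d\iint\gr_\infty(x,y)\,\eta_{\alpha_1\alpha_2}(x)\,\overline{\eta_{\alpha_1\alpha_2}(y)}.
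\]
This number is unchanged if we interchange $\alpha_1$ and $\alpha_2$. It is also unchanged if we apply one permutation to the entries of all elements of $A$, since this amounts to an automorphism of $\PP^1$ permuting $0,1,\infty$. The entries of $\alpha_1-\alpha_2$ have sum zero, so by these operations we can always arrange that
\begin{equation}\label{eq_position}
a_1\leq a_2,\qquad b_1\leq b_2,\qquad c_1>c_2.
\end{equation}

\begin{prop}\label{prop_K}
If \eqref{eq_position} holds, then
\begin{equation}\label{eq_K}
K(\alpha_1,\alpha_2)=\Theta(\alpha_1,\alpha_2)-\Theta(\alpha_1,\alpha_2^*).
\end{equation}
\end{prop}

\begin{proof}
We write $\eta:=\eta_{\alpha_1\alpha_2}$ and $\phi:=\int\gr_\infty(\cdot,y)\,\eta(y)$. The function $\phi$ is smooth, has character $\alpha_1-\alpha_2$, and satisfies $\ddc\phi=-\eta$. Thus
\begin{equation}\label{eq_dirichlet}
\overline\partial\partial\phi=\frac{\pi\sqrt{k_1k_2}}{2d}\,\dd W_1\wedge\overline{\dd W_2},\qquad
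K(\alpha_1,\alpha_2)=\frac{i\,d}\pi\int_{X(\CC)}\partial\phi\wedge\overline{\partial\phi}.
\end{equation}

We first determine $\partial\phi$. Let $W^*$ and $\nu^*$ be attached to $\alpha_2^*$, and put
\[
h:=\overline{W_2}-W^*=\overline{(W_2-1)}-(W^*-1).
\]
These two expressions show that $h$ is multiplied by $e^{-2\pi ia_2}$ along a loop around $0$, and by $e^{-2\pi ib_2}$ along a loop around $1$. So $h$ is a function on the complement of the cusps in $X(\CC)$, with character $-\alpha_2$. Near a cusp above $0$ or $1$, it is the sum of a holomorphic and an antiholomorphic function. Near a cusp above $\infty$, it is the sum of an antiholomorphic function and a meromorphic function of size $O(|t|^{c_2})$. The product of the latter with $\dd W_1$ is $O(|t|^{c_2-c_1})\,\dd t/t$, which is holomorphic because $c_1>c_2$.

Hence $h\,\dd W_1$ is smooth on $X(\CC)$. By \eqref{eq_dirichlet}, the form
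\[
\partial\phi+\frac{\pi\sqrt{k_1k_2}}{2d}\,h\,\dd W_1
\]
is a holomorphic differential with character $\alpha_1-\alpha_2$. By \eqref{eq_position}, either this character has a zero entry, or its representative in $(0,1)^3$ has sum $2$. It does not lie in $A^+$, so the differential vanishes. Now \eqref{eq_dirichlet} becomes
\[
K(\alpha_1,\alpha_2)=\int_\CC F\,\nu_1,\qquad F:=\frac\pi2k_2|h|^2.
\]

Since $h$ is harmonic and $k_{\alpha_2^*}=-k_2$, we have $\ddc F=\nu_2-\nu^*$. We apply Green's formula to $F$ and $q_1$. The boundary term on a circle of large radius $r$ is $O(r^{2c_2-2c_1})$. Those on small circles around $0$ and $1$ also tend to zero, as both functions are bounded there and their gradients are $o(1/\text{radius})$. With Lemmas \ref{lem_potential} and \ref{lem_area}, we obtain
\begin{align*}
K(\alpha_1,\alpha_2)&=\frac\pi2k_2\int_0^1(W_2-W^*)^2\,\dd W_1+\int q_1\,\nu_2-\int q_1\,\nu^*\\
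&=T(\alpha_1,\alpha_2)-T(\alpha_1,\alpha_2^*)-\pi k_2\int_0^1W_2W^*\,\dd W_1.
\end{align*}

It remains to expand $W_2W^*$. For every triple $\alpha$, we have the standard identities
\[
W_\alpha(x)=\frac{x^a(1-x)^b}{aB(a,b)}\sum_{n\geq0}\frac{(a+b)_n}{(a+1)_n}x^n,\qquad B(a,b)B(1-a,1-b)=\frac{\pi k_\alpha}c.
\]
Inserting them into $(W_2W^*)'=W^*W_2'+W_2(W^*)'$ and integrating, we find
\[
\pi k_2\,W_2(x)W^*(x)=\sum_{n\geq1}\left(\frac{(c_2)_n}{(1-a_2)_n}-\frac{(-c_2)_n}{(a_2)_n}\right)\frac{x^n}n.
\]
The integral of this series against $\beta_1$ is $S(\alpha_1,\alpha_2)-S(\alpha_1,\alpha_2^*)$, and \eqref{eq_K} follows.
\end{proof}

\section{The contribution of the finite places}\label{sect:5}
In this section, we fix a prime $p$ and compute $I_p$ and $\varphi_p$. The discs defined below are those of Coleman and McCallum \cite{colemanmccallum}; shifted centres for $p=2,3$ appear in the work of Obus \cite{obus}. We include a proof, since we need one statement covering all characters and all primes.

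We write $|\cdot|=|\cdot|_p$ and $\rho:=p^{-1/(p-1)}$. For $x\in\QQ$, we put $\|x\|_p:=|x|/\rho$ if $|x|>1$, and $\|x\|_p:=1$ otherwise. For $\alpha\in A^+$, we define the radius
\[
r_\alpha:=\bigl(\|a\|_p\,\|b\|_p\,\|c\|_p^{-3}\bigr)^{1/2}.
\]
We define the centre $z_\alpha:=0$ if $a$ or $c$ is $p$-integral, and $z_\alpha:=1$ if only $b$ is $p$-integral. If none of $a,b,c$ is $p$-integral, we put $s:=a+b$ and
\[
z_\alpha:=\frac as+\begin{cases}0&\text{if }p\geq5,\\ \sqrt[3]{ab(a-b)/s^5}&\text{if }p=3,\\ \sqrt{i\,ab/s^3}&\text{if }p=2,\end{cases}
\]
with $i^2=-1$ and any choice of the roots in $\CC_p$. Let $\xi_\alpha=\xi_{-\alpha}$ be the point of the Berkovich line given by the disc $|t-z_\alpha|\leq r_\alpha$, and set
\begin{equation}\label{eq_Jp}
J_p(\alpha_1,\alpha_2):=\log\max\bigl(|z_{\alpha_1}-z_{\alpha_2}|,\,r_{\alpha_1},\,r_{\alpha_2}\bigr)\in\QQ\log p.
\end{equation}
This number is zero for $p\nmid N$. We denote the completed residue field of a point $\xi$ by $\sH(\xi)$, and write $H^1$ for \'etale cohomology with coefficients in $\overline\QQ_\ell$, where $\ell\neq p$.

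\begin{lem}\label{lem_discs}
Let $\alpha\in A^+$, let $\sH:=\sH(\xi_\alpha)$, and let $C$ be the residue curve of $\sH(f_\alpha)$. Then every faithful character of the cyclic group $\mathrm{Gal}(\sH(f_\alpha)/\sH)$ occurs in $H^1(C)$.
\end{lem}

\begin{proof}
We use two standard facts. First, by the Grothendieck--Ogg--Shafarevich formula, a non-trivial character of a cyclic cover of $\PP^1$ over $\overline{\mathbb F}_p$ occurs in $H^1$ if its conductor has degree $3$.

Second, let $\varpi^{p-1}=-p$, so that $|\varpi|=\rho$. For analytic functions on a closed disc, we write $\equiv$ for congruence modulo constants and functions of norm $<\rho$. The latter have an analytic exponential. Let $Q$ be analytic of norm $\leq1$, and suppose that a branch of an algebraic function $f$ satisfies $\log f\equiv\varpi Q$. Then $f$ generates the same extension as a $p$-th root $1+\varpi Z$ of $\exp(p\varpi Q)$, and the equation for $Z$ reduces to $Z-Z^p=\overline Q$.

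We write $f:=f_\alpha$. If two of $a,b,c$ are $p$-integral, then so is the third. This leaves three cases.

\emph{Case 1: $a,b,c$ are $p$-integral.} Then $\xi_\alpha$ is the Gauss point and $C$ is the tame cover defined by $t^a(1-t)^b$. Every faithful character is ramified at $0,1,\infty$.

\emph{Case 2: exactly one of $a,b,c$ is $p$-integral.} Using $t\mapsto1-t$ and $t\mapsto1/t$, we may assume that it is $b$. The disc is then given by $t=1+\varpi u/a$ with $|u|\leq1$, and on it $a\log t\equiv\varpi u$. Let $m>1$ be the denominator of $b$. Then $C$ is the compositum of the covers $Z-Z^p=u$ and $Y^m=u$. A faithful character has conductor $1$ at $u=0$ and conductor $2$ at $u=\infty$.

\emph{Case 3: none of $a,b,c$ is $p$-integral.} Then $|a|$, $|b|$, and $|s|=|c|$ are at least $p$. We choose $\delta$ with $\delta^2=ab/s^3$, so that $r_\alpha=|\delta|\rho^{1/2}$, and substitute $t=a/s+\delta w$. This gives
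\begin{equation}\label{eq_dlog}
\dd\log f=-\frac{w\,\dd w}{(1-xw)(1-yw)},\qquad x:=\frac{\delta s}b,\quad y:=-\frac{\delta s}a.
\end{equation}
As $|a|\leq\max(|b|,|s|)$, we have $|x|^2=|a/(bs)|\leq1/p$, and likewise $|y|^2\leq1/p$. Hence, on $|w|\leq1$, the form \eqref{eq_dlog} has the primitive
\[
\Phi(w)=-\sum_{j\geq2}\frac{e_j}jw^j,\qquad e_2=1,\quad e_3=x+y,\quad|e_j|\leq p^{1-j/2}.
\]

Let $p\geq5$. Then $|e_j/j|\leq1$ for all $j\geq3$, so $\Phi\equiv-w^2/2$ on $|w|\leq\rho^{1/2}$. With $w=\sqrt\varpi\,u$, the curve $C$ is $Z^p-Z=u^2/2$. Its non-trivial characters have conductor $3$.

Let $p=3$. Since $\delta^3e_3=ab(a-b)/s^5$, the disc is given by $w=w_1+v$ with $w_1^3=e_3$ and $|v|\leq3^{-1/4}$. We have $|w_1|\leq3^{-1/6}$ and $|e_j/j|\leq1$ for $j\geq4$. As $\rho=3^{-1/2}$, we obtain
\[
\Phi\equiv-w_1v-\frac{v^2}2-\frac{w_1^3v^3}3\equiv\log(1-w_1v)-\frac{v^2}2.
\]
After dividing $f$ by $1-w_1v$, we conclude as for $p\geq5$.

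Let $p=2$, so that $\rho=1/2$. The disc is given by $w=w_1+v$ with $w_1^2=i$ and $|v|\leq2^{-1/2}$. We write $\Phi'(w_1+v)=\sum_jd_jv^j$. Then $|d_0|=|d_1|=1$ and $|d_j|\leq2^{(1-j)/2}$ for $j\geq1$. From \eqref{eq_dlog} we get
\[
d_1/d_0^2=-(1/\Phi')'(w_1)=i+xy,\qquad|xy|\leq1/2.
\]
We substitute $v=\sqrt{-2/d_1}\;u$, where $|u|\leq1$. For $j\geq2$, the coefficient of $u^j$ in $\Phi$ has absolute value at most $2^{1-j}/|j|$. Therefore
\[
\Phi\equiv\theta u-u^2+2\sigma u^4,\qquad|\sigma|\leq1,\quad\theta^2=-2/(i+xy).
\]
We have $|\theta^2/2-i|\leq1/2$, and hence $|\theta-1-i|\leq1/2$. As $2\Phi\equiv-2u^2$, the function $f^2$ does not lie in $\sH$.

The substitution $u=\frac12\log(1+2Y)$ defines a map of degree two between closed unit discs, and thus a quadratic extension $\sH'$ of $\sH$. The series $u-Y+Y^2$ has norm $1/2$, so on $|Y|\leq1$ we have
\begin{align*}
\Phi&\equiv\theta Y-(\theta+1)Y^2+2Y^3-Y^4+2\sigma(Y^4+Y^8),\\
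\log(1+\theta Y)&\equiv\theta Y-\frac{\theta^2}2Y^2-\frac{\theta^4}4Y^4-\frac{\theta^8}8Y^8.
\end{align*}
The difference of the right-hand sides is $2Q$, where $Q$ has integral coefficients and $\overline Q$ is the sum of $Y^3$ and an additive polynomial. Thus $\sH'=\sH(f^2)$, the extension $\sH(f)/\sH$ has degree $4$, and $C$ is the curve $Z^2+Z=\overline Q$ of genus one. The square of a generator of the Galois group has the $Y$-line as quotient, so it acts as $-1$ on $H^1(C)$. As the generator has integral trace, both primitive fourth roots of unity occur as its eigenvalues.
\end{proof}

\begin{prop}\label{prop_finite}
We have $b_1(X_p)=0$ and $\nu_p=\frac1g\sum_{\alpha\in A^+}\delta_{\xi_\alpha}$. In particular,
\[
I_p=\frac1{g^2}\sum_{\alpha_1,\alpha_2\in A^+}J_p(\alpha_1,\alpha_2).
\]
The point $\xi_\alpha$ depends only on the $p$-primary component of $\alpha\in A^\circ$.
\end{prop}

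\begin{proof}
For a point $\xi$ of type $2$ of the line, let $H_\xi:=\bigoplus_{t(y)=\xi}H^1(C_y)$. This representation of $G$ is induced from the representation $H^1(C_y)$ of the stabilizer of one point $y$. For $\xi=\xi_\alpha$, the curve $C_y$ covers the curve $C$ of Lemma \ref{lem_discs}. By that lemma and Frobenius reciprocity, the characters $\alpha$ and $-\alpha$ occur in $H_{\xi_\alpha}$.

This accounts for $2g$ distinct characters. By \eqref{eq_genus}, we conclude that $b_1(X_p)=0$ and that $H_\xi$ is exactly the sum of the $\alpha\in A^\circ$ with $\xi_\alpha=\xi$. The formula for $\nu_p$ follows.

The last claim is clear in Cases 1 and 2. In Case 3, the disc of $\xi_\alpha$ contains neither $0$ nor $1$. If $\alpha'\in A^\circ$ and $\alpha'-\alpha$ has order prime to $p$, then $f_{\alpha'-\alpha}$ is analytic on this disc. So $\alpha'$ and $\alpha$ agree on the stabilizer of $y$, and $\alpha'$ occurs in $H_{\xi_\alpha}$.
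\end{proof}

Let $\xi_0$ be the Gauss point. For a point $\xi$ of type $2$ or $3$, let $n(\xi)$ be the number of points of $X_p$ above it, which is the number of $\gamma\in A$ with $f_\gamma\in\sH(\xi)$. We have $n(\xi_0)=1$, because $t^j(1-t)^k$ is an $N$-th power in $\overline{\mathbb F}_p(t)$ only if $N$ divides $j$ and $k$. We put
\begin{equation}\label{eq_lambda}
\lambda_p(\alpha):=\int_{[\xi_0,\xi_\alpha]}\bigl(n(\xi)-1\bigr)\,\dd\ell(\xi).
\end{equation}

\begin{prop}\label{prop_phip}
With all sums taken over $A^+$, we have
\[
\varphi_p=\frac2d\Biggl(\frac1g\sum_{\alpha_1,\alpha_2}J_p(\alpha_1,\alpha_2)-\sum_\alpha J_p(\alpha,\alpha)+\sum_\alpha\lambda_p(\alpha)\Biggr).
\]
\end{prop}

\begin{proof}
Let $\mathcal T$ be the union of the segments $[\xi_0,\xi_\alpha]$. Its preimage in $X_p$ is a finite tree, and $G$ fixes its root, the point above $\xi_0$. The stabilizer of a point fixes the path from that point to the root. Hence $n$ is non-decreasing along each segment, and we may subdivide $\mathcal T$ so that $n$ takes a constant value $n_e$ on each open edge $e$.

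Let $g_e$ be the number of $\alpha\in A^+$ with $e\subseteq[\xi_0,\xi_\alpha]$. Each of the $n_e$ edges above $e$ cuts off the genus $g_e/n_e$. It is mapped to $e$ with degree $d/n_e$, so it has length $n_e\ell(e)/d$. By \eqref{eq_phitree},
\[
\varphi_p=\frac2d\sum_e\Bigl(n_eg_e-\frac{g_e^2}g\Bigr)\ell(e)=\frac2d\sum_e\Bigl(\frac{g_e(g-g_e)}g+(n_e-1)g_e\Bigr)\ell(e).
\]
The second summand adds up to $\sum_\alpha\lambda_p(\alpha)$. Moreover, $2\sum_eg_e(g-g_e)\ell(e)$ is the sum over all $(\alpha_1,\alpha_2)$ of the distance between $\xi_{\alpha_1}$ and $\xi_{\alpha_2}$. This distance is $2J_p(\alpha_1,\alpha_2)-J_p(\alpha_1,\alpha_1)-J_p(\alpha_2,\alpha_2)$, and the claim follows.
\end{proof}

\begin{lem}\label{lem_prime}
Let $N=p\geq5$. Then $\lambda_p(\alpha)=0$ for all $\alpha\in A^+$. We have $J_p(\alpha_1,\alpha_2)=-\frac p{2(p-1)}\log p$ if $\alpha_1$ and $\alpha_2$ generate the same group, and $J_p(\alpha_1,\alpha_2)=0$ otherwise.
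\end{lem}

\begin{proof}
All radii equal $p^{-p/(2p-2)}$, which lies between $1/p$ and $1$. The centre $a/(a+b)$ lies in $\ZZ_p$, and its class modulo $p$ determines, and is determined by, the group generated by $\alpha$. This gives $J_p$. It also shows that $H_{\xi_\alpha}$ has dimension $p-1$. This dimension is divisible by $n(\xi_\alpha)$, which is a power of $p$. Hence $n(\xi_\alpha)=1$, and $n=1$ on all of $[\xi_0,\xi_\alpha]$.
\end{proof}

\section{An explicit formula for the self-intersection number}\label{sect:6}
We now add up the local contributions. The diagonal terms turn out to cancel.

\begin{lem}\label{lem_diagonal}
We have $J_\infty(\alpha,\alpha)=\frac14\bigl(\Psi(a)+\Psi(b)-3\Psi(c)\bigr)$ and $\sum_v\sum_{\alpha\in A^+}J_v(\alpha,\alpha)=0$.
\end{lem}

\begin{proof}
The first formula is the derivative of the complex Selberg integral of \cite{dotsenkofateev}, but it also follows from \eqref{eq_Jinf}. Indeed, \eqref{eq_Esym} gives $T(\alpha,\alpha)=\frac\pi4(\cot\pi a+\cot\pi b+\cot\pi c)$. Differentiating Dixon's formula
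\[
{}_3F_2\left(\begin{matrix}\eps,\ a,\ c\\1+\eps-a,\ 1+\eps-c\end{matrix};1\right)
=\frac{\Gamma(1+\frac\eps2)\Gamma(1+\eps-a)\Gamma(1+\eps-c)\Gamma(b+\frac\eps2)}{\Gamma(1+\eps)\Gamma(1+\frac\eps2-a)\Gamma(1+\frac\eps2-c)\Gamma(b+\eps)}
\]
at $\eps=0$ gives $2S(\alpha,\alpha)=\psi(1-a)+\psi(1-c)-\psi(b)-\psi(1)$. We conclude by the reflection formula.

Both $\Psi$ and $\|\cdot\|_p$ are invariant under $x\mapsto1-x$, so in the second claim we may sum over $A^\circ$. This set is stable under $(\ZZ/N\ZZ)^\times$. By M\"obius inversion of $\sum_{j=1}^m(\psi(j/m)-\psi(1))=-m\log m$, the mean of $\Psi$ over the fractions in $(0,1)$ with exact denominator $m>1$ equals
\[
-2\log m-2\sum_{p\mid m}\frac{\log p}{p-1}=-2\sum_p\log\|1/m\|_p.
\]
Hence the mean of $J_\infty(\alpha,\alpha)$ over an orbit of $(\ZZ/N\ZZ)^\times$ is $-\frac12\sum_p\log\bigl(\|a\|_p\|b\|_p\|c\|_p^{-3}\bigr)$. This equals $-\sum_pJ_p(\alpha,\alpha)$, which is constant on the orbit.
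\end{proof}

\begin{mthm}\label{thm_main}
Let $X=X_A$ be an abelian cover of $\PP^1$ of degree $d$ and genus $g\geq2$, unramified outside $0,1,\infty$. Let $J_\infty$, $K$, $J_p$, and $\lambda_p$ be given by \eqref{eq_Jinf}, \eqref{eq_K}, \eqref{eq_Jp}, and \eqref{eq_lambda}, where for $K$ the pair is first brought into the position \eqref{eq_position}. Then, with all triples running through $A^+$,
\begin{align*}
\omega_\ad^2&=\frac{4(g-1)}{g\,d}\sum_{\alpha_1,\alpha_2}\Bigl(J_\infty(\alpha_1,\alpha_2)+\sum_{p\mid d}J_p(\alpha_1,\alpha_2)\Bigr),\\
\varphi_\infty&=\frac2d\Biggl(\frac1g\sum_{\alpha_1,\alpha_2}J_\infty(\alpha_1,\alpha_2)-\sum_\alpha J_\infty(\alpha,\alpha)+\sum_{\alpha_1\neq\alpha_2}K(\alpha_1,\alpha_2)\Biggr),\\
\langle\Delta,\Delta\rangle&=\frac g{g-1}\,\omega_\ad^2-\frac2d\Biggl(\sum_{\alpha_1\neq\alpha_2}K(\alpha_1,\alpha_2)+\sum_{p\mid d}\sum_\alpha\lambda_p(\alpha)\Biggr).
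\end{align*}
\end{mthm}

\begin{proof}
For $p\nmid d$, every $\xi_\alpha$ is the Gauss point, so $J_p$ and $\lambda_p$ vanish. The first formula therefore follows from Propositions \ref{prop_energy}, \ref{prop_J}, and \ref{prop_finite}.

In the expression \eqref{eq_zhang} for $\varphi_\infty$, the off-diagonal terms are given by $K$. For the diagonal terms, put $\phi_\alpha:=\int\gr_\infty(\cdot,y)\,\eta_{\alpha\alpha}(y)$. Then $\ddc\phi_\alpha=\mu_\infty-\eta_{\alpha\alpha}$, so $\phi_\alpha$ differs from $\frac1d(u_\infty-U_\alpha)\circ t$ by a constant. Since $\int\phi_\alpha\,\mu_\infty=0$, we obtain
\[
\sum_\alpha\int\phi_\alpha\,\eta_{\alpha\alpha}=\frac1d\sum_\alpha\int(u_\infty-U_\alpha)(\nu_\alpha-\nu_\infty)=\frac1d\Bigl(g\,I_\infty-\sum_\alpha J_\infty(\alpha,\alpha)\Bigr).
\]
This proves the second formula.

By the first two formulas, Proposition \ref{prop_phip}, and Lemma \ref{lem_diagonal},
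\[
\sum_v\varphi_v=\frac{\omega_\ad^2}{2g-2}+\frac2d\Biggl(\sum_{\alpha_1\neq\alpha_2}K(\alpha_1,\alpha_2)+\sum_{p\mid d}\sum_\alpha\lambda_p(\alpha)\Biggr).
\]
The third formula now follows from \eqref{eq_zhang}.
\end{proof}

\begin{rem}
Let $A$ be generated by $\alpha_1=(\frac15,\frac15,\frac35)$. Then $X$ is the curve $y^2+y=x^5$ of \cite{bmm}, and the other element of $A^+$ is $\alpha_2=(\frac25,\frac25,\frac15)$. Numerically, $J_\infty(\alpha_1,\alpha_2)\approx1.2749$ and $K(\alpha_1,\alpha_2)\approx0.5380$. With Lemmas \ref{lem_prime} and \ref{lem_diagonal}, we get
\[
\omega_\ad^2=\tfrac45\bigl(J_\infty(\alpha_1,\alpha_2)-\tfrac58\log5\bigr)\approx0.2152,
\]
in agreement with \cite{bmm}. To the same precision, $\langle\Delta,\Delta\rangle=2\omega_\ad^2-\frac45K(\alpha_1,\alpha_2)$ vanishes, as it must for a hyperelliptic curve.

For the Klein quartic, $A^+$ consists of the cyclic permutations of $(\frac17,\frac27,\frac47)$, and we obtain
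\[
\omega_\ad^2=\frac8{21}\sum_{\alpha_1,\alpha_2}\Theta(\alpha_1,\alpha_2)-2\log7,\qquad
\langle\Delta,\Delta\rangle=\frac32\,\omega_\ad^2-\frac27\sum_{\alpha_1\neq\alpha_2}K(\alpha_1,\alpha_2).
\]
\end{rem}

\section{The Fermat curves}\label{sect:7}
In this section, we take $A=A_N$ with $N\geq4$, so that $d=N^2$ and $2g=(N-1)(N-2)$. We first simplify $I_\infty$, then pass to the minimal regular model, and finally let $N$ tend to infinity.

\begin{lem}\label{lem_fermat}
We have $u_\infty(0)=0$ and, with $R$ as in \eqref{eq_R},
\[
I_\infty=\frac\pi g\sum_{j=1}^{N-1}(N-j)\cot\frac{\pi j}N-\frac1{g^2}\sum_{\alpha_1,\alpha_2\in A^+}R(\alpha_1,\alpha_2).
\]
\end{lem}

\begin{proof}
The set $A^+$ is stable under permutations of the entries. Hence $\Psi(a)-\Psi(c)$ has mean zero, so $u_\infty(0)=0$ by Lemma \ref{lem_potential}, and $I_\infty$ is the mean of $\Theta$. Let $m$ be the mean of $\cot\pi c$. By \eqref{eq_Esym},
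\[
\Theta+R=\frac\pi2k_2\,E(a_2,b_2;a_1,b_1)+\frac\pi2(\cot\pi c_1+\cot\pi c_2)\,E(c_1,a_1;c_2,a_2).
\]
Interchanging $a_j$ and $b_j$ for $j=1,2$ replaces $E$ by $1-E$ in the first summand. Interchanging $\alpha_1$ and $\alpha_2$ does the same in the second. So each summand has mean $\pi m/2$. Finally, $c$ takes the value $j/N$ exactly $N-1-j$ times, and $\sum_{j=1}^{N-1}\cot(\pi j/N)=0$.
\end{proof}

In the next theorem, $\overline\omega$ is the relative dualizing sheaf over $\ZZ[\zeta_p]$, and its self-intersection number is not divided by the degree of the field.

\begin{thm}\label{thm_minimal}
Let $N=p\geq5$ be a prime, and let $I_\infty$ be as in Lemma \ref{lem_fermat}. Then
\[
\omega_\ad^2=(p-3)\Bigl(\frac{2g}p\,I_\infty-\frac12\log p\Bigr),
\]
and the minimal regular model of $F_p$ over $\ZZ[\zeta_p]$ satisfies
\[
\overline\omega^2=(p-1)(p-3)\Bigl(\frac{2g}p\,I_\infty+\log p\Bigr).
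\]
\end{thm}

\begin{proof}
The elements of $A^+$ are distributed evenly among $p-2$ cyclic groups. Lemma \ref{lem_prime} thus gives $I_p=-\frac p{4g}\log p$. As $2g-2=p(p-3)$, the first formula follows from Proposition \ref{prop_energy}.

For the second one, we use McCallum's regular model $\mathfrak F$, see \cite{mccallum} and \cite[\S\S5--6]{curillakuehn}. It is smooth away from the prime above $p$, and all components of its geometric fibre at that prime are smooth rational curves. One of them, $L$, has self-intersection $-1$, and contracting it gives the minimal regular model. The components meeting $L$ have intersection number $1$ with $L$ and self-intersection $-p$. All others have self-intersection $-2$. A cusp $P$ above $0$ and a cusp $Q$ above $\infty$ define disjoint sections, which pass through two distinct components $L_P$, $L_Q$ meeting $L$.

We argue as in \cite{abbesullmo, curillakuehn}. By adjunction, $\omega_{\mathfrak F}$ has degree $-1$, $p-2$, $0$ on the three kinds of components. Hence the classes
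\[
\overline\omega_{\mathfrak F}-(2g-2)P-(p-2)L-(p-3)L_P\qquad\text{and}\qquad P-Q+\tfrac1p(L_P-L_Q)
\]
are orthogonal to all components. They are torsion on the generic fibre, so their self-intersection is zero by the theorem of Faltings and Hriljac. With $\overline\omega_{\mathfrak F}\cdot P=-P^2$, this means
\[
\overline\omega_{\mathfrak F}^2+4g(g-1)P^2=\bigl((p-2)(p-4)-p(p-3)^2\bigr)\log p,\qquad(P-Q)^2=-\frac2p\log p.
\]
The first equation holds for $Q$ as well. Thus $P^2=Q^2=P\cdot Q-\frac1p\log p$, and
\[
\overline\omega_{\mathfrak F}^2=-4g(g-1)\,P\cdot Q+(p^2-4p+2)\log p.
\]
Contracting $L$ adds $\log p$, which turns the last coefficient into $(p-1)(p-3)$.

The group $G$ acts transitively on the pairs $(P,Q)$. By Proposition \ref{prop_energy} and Lemma \ref{lem_fermat}, we therefore have $p^4\,\gr_\infty(P,Q)=\gr_\infty(D_0,D_\infty)=-p^2I_\infty$. Summing over the $p-1$ complex embeddings gives $P\cdot Q=-(p-1)I_\infty/p^2$, and the second formula follows.
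\end{proof}

Let $\Sigma$ be the open triangle of positive triples and $\gamma$ be Euler's constant. We put
\[
\kappa_\infty:=2\gamma-2\log2\pi-4\int_{\Sigma\times\Sigma}R(\alpha_1,\alpha_2)\,\dd a_1\,\dd b_1\,\dd a_2\,\dd b_2.
\]
For a power $q$ of $p$, every element of $A_q$ is the $p$-primary component of an element of some $A_N^\circ$. By Proposition \ref{prop_finite}, the function $J_p$ thus extends to $A_q\times A_q$. We let $\kappa(q)\in\QQ\log p$ be its mean.

\begin{thm}\label{thm_asymptotic}
The integral defining $\kappa_\infty$ converges absolutely, and for all $N\geq4$ we have
\[
\frac{\omega_\ad^2(F_N)}{2g-2}=2\log N+\kappa_\infty+\sum_{p^n\| N}\kappa(p^n)+O\Bigl(\frac{\log^2N}N\Bigr).
\]
For every prime $p$, we have $\kappa(p)=\frac{3p^2-3p+4}{2p^3}\log p$. The minimal regular model of $F_p$ over $\ZZ[\zeta_p]$ satisfies
\[
\overline\omega^2=(p-1)(2g-2)\Bigl(2\log p+\kappa_\infty+O\Bigl(\frac{\log^2p}p\Bigr)\Bigr).
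\]
\end{thm}

\begin{proof}
The function $\pi(1-x)\cot\pi x-1/x$ is continuously differentiable on $[0,1]$ and has integral $-\log2\pi$. The first term in Lemma \ref{lem_fermat} is therefore
\[
2(\log N+\gamma-\log2\pi)+O(N^{-1}\log N).
\]

To treat the second term, let $\eps$ be the least of the six entries of $(\alpha_1,\alpha_2)\in\Sigma\times\Sigma$, and let $M$ be the sum of $1/(x+y)$ over the fifteen pairs of entries. We claim that
\begin{equation}\label{eq_bounds}
|R|\ll M,\qquad|\nabla R|\ll M/\eps.
\end{equation}
For $0<x,y\leq2$, we have $1/B(x,y)\asymp xy/(x+y)$. So the beta distribution with parameters $(x,y)$ has density $\ll xu^{x-1}$ at $u\in(0,\frac12]$. It gives mass $\ll u^x$ to $[0,u]$, mass $\ll u^y$ to $[1-u,1]$, and mass $\ll x/(x+y)$ to $[\frac12,1]$. Splitting \eqref{eq_E} at $s_2=\frac12$, we find
\[
E(x_1,y_1;x_2,y_2)\ll\frac{x_2}{x_1+x_2}+\frac{x_2}{x_2+y_2}.
\]
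The product of the two factors $E$ in \eqref{eq_R} is thus $\ll\min(1,c_1M,c_2M)$, while $|\cot\pi c|\ll1/c+1/(a+b)$. The series $S$ is the mean of $-\log(1-s_1s_2)$ for independent beta distributions with parameters $(a_1,b_1)$ and $(c_2,b_2)$. Since $1-s_1s_2\geq\max(1-s_1,1-s_2)$, it is $\ll1/(b_1+b_2)$. This proves the first bound in \eqref{eq_bounds}.

If the $a_j$ and $b_j$ are moved by complex numbers of modulus at most $\eps/4$, each entry changes by at most half its size. The factors $1/B$ then grow by a bounded factor at most, and the integrands are bounded in modulus by those for the real parts. So the same estimate holds on this polydisc, and Cauchy's inequality gives the second bound.

Any two of the six entries are independent affine coordinates on $\Sigma\times\Sigma$. It follows that $M$ is integrable, and that its integral over the region $\eps\leq5/N$ is $O(N^{-1}\log N)$. As $M/\eps$ is bounded by a multiple of the sum of $1/(xy)$ over the fifteen pairs, its mean over $A^+\times A^+$ is $O(\log^2N)$. At each point of $A^+\times A^+$ with $\eps\geq4/N$, the value of $R$ differs from its mean over the cube of side $1/N$ centred there by $O(M/(N\eps))$. At the remaining points, $R$ itself is $O(M/(N\eps))$. Altogether, we obtain
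\[
I_\infty=2\log N+\kappa_\infty+O(N^{-1}\log^2N).
\]

Let $q=p^n$ divide $N$ exactly. Then $I_p$ is the mean of $J_p$ over $A^\circ\times A^\circ$, and $\kappa(q)$ is its mean over $A\times A$. Since $J_p\ll\log q$ and $A\setminus A^\circ$ has $3N-2$ elements, we have $I_p=\kappa(q)+O(N^{-1}\log q)$. The two asymptotic formulas now follow from Proposition \ref{prop_energy} and Theorem \ref{thm_minimal}, because $2g/N^2=1+O(1/N)$.

It remains to compute $\kappa(p)$. Put $r:=p^{-p/(p-1)}$ and $w:=(p-1)/p^2$. The zero element of $A_p$ gives the Gauss point. The non-zero elements give $p+1$ points, each with weight $w$. These are the discs of radius $r$ around $0$ and $1$, the disc of radius $1/r$ around $0$, and $p-2$ discs of radius $\sqrt r$ in the other rational residue classes. Hence
\[
\kappa(p)=\Bigl(2w-3w^2-\frac{p-2}2\,w^2\Bigr)\log\frac1r=\frac{3p^2-3p+4}{2p^3}\log p.\qedhere
\]
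\end{proof}

\begin{thebibliography}{99}

\bibitem{abbesullmo}
A.~Abbes, E.~Ullmo, \emph{Auto-intersection du dualisant relatif des courbes modulaires $X_0(N)$}, J. Reine Angew. Math. \textbf{484} (1997), 1--70.

\bibitem{bmm}
J.-B.~Bost, J.-F.~Mestre, L.~Moret-Bailly, \emph{Sur le calcul explicite des ``classes de Chern'' des surfaces arithm\'etiques de genre $2$}, Ast\'erisque \textbf{183} (1990), 69--105.

\bibitem{colemanmccallum}
R.~Coleman, W.~McCallum, \emph{Stable reduction of Fermat curves and Jacobi sum Hecke characters}, J. Reine Angew. Math. \textbf{385} (1988), 41--101.

\bibitem{curillakuehn}
C.~Curilla, U.~K\"uhn, \emph{On the arithmetic self-intersection numbers of the dualizing sheaf for Fermat curves of prime exponent}, arXiv:0906.3891.

\bibitem{curillamueller}
C.~Curilla, J.~S.~M\"uller, \emph{The minimal regular model of a Fermat curve of odd squarefree exponent and its dualizing sheaf}, arXiv:1605.04548.

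\bibitem{dolcemercuri}
P.~Dolce, P.~Mercuri, \emph{Intersection matrices for the minimal regular model of $X_0(N)$ and applications to the Arakelov canonical sheaf}, arXiv:2304.12068.

\bibitem{dotsenkofateev}
Vl.~S.~Dotsenko, V.~A.~Fateev, \emph{Four-point correlation functions and the operator algebra in 2D conformal invariant theories with central charge $c\leq1$}, Nuclear Phys. B \textbf{251} (1985), 691--734.

\bibitem{gradospippich}
M.~Grados, A.-M.~von Pippich, \emph{Self-intersection of the relative dualizing sheaf on modular curves $X(N)$}, arXiv:2205.11437.

\bibitem{grossschoen}
B.~H.~Gross, C.~Schoen, \emph{The modified diagonal cycle on the triple product of a pointed curve}, Ann. Inst. Fourier \textbf{45} (1995), 649--679.

\bibitem{harris}
B.~Harris, \emph{Homological versus algebraic equivalence in a Jacobian}, Proc. Nat. Acad. Sci. U.S.A. \textbf{80} (1983), 1157--1158.

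\bibitem{dejong}
R.~de Jong, \emph{Local heights on Galois covers of the projective line}, arXiv:0911.1271.

\bibitem{kuehn}
U.~K\"uhn, \emph{On the arithmetic self-intersection number of the dualizing sheaf on arithmetic surfaces}, arXiv:0906.2056.

\bibitem{kuehnmueller}
U.~K\"uhn, J.~S.~M\"uller, \emph{Lower bounds on the arithmetic self-intersection number of the relative dualizing sheaf on arithmetic surfaces}, arXiv:1205.3274.

\bibitem{mayer}
H.~Mayer, \emph{Self-intersection of the relative dualizing sheaf on modular curves $X_1(N)$}, arXiv:1212.1294.

\bibitem{mccallum}
W.~McCallum, \emph{The degenerate fibre of the Fermat curve}, in: Number theory related to Fermat's last theorem, Progr. Math. \textbf{26}, Birkh\"auser, 1982, 57--70.

\bibitem{obus}
A.~Obus, \emph{Fields of moduli of three-point $G$-covers with cyclic $p$-Sylow, I}, Algebra Number Theory \textbf{6} (2012), 833--883.

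\bibitem{otsubo}
N.~Otsubo, \emph{On the Abel--Jacobi maps of Fermat Jacobians}, Math. Z. \textbf{270} (2012), 423--444.

\bibitem{rohrlich}
D.~E.~Rohrlich, \emph{Points at infinity on the Fermat curves}, Invent. Math. \textbf{39} (1977), 95--127.

\bibitem{zhang1}
S.~Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993), 171--193.

\bibitem{zhang2}
S.~Zhang, \emph{Gross--Schoen cycles and dualising sheaves}, Invent. Math. \textbf{179} (2010), 1--73.

\end{thebibliography}

\end{document}
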